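\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ee}{\mathrm{e}}

\title{Expansion of Random Graphs:\\ A First-Moment Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, elementary proof that random graphs are almost Ramanujan. It treats random regular graphs of every degree together with random coverings of an arbitrary base graph.

Let $\Gamma$ be a random $n$-covering of a finite connected graph $\Omega$, and let $\rho$ be the spectral radius of the universal cover. Puder showed that asymptotically almost surely the new eigenvalues of $\Gamma$ are at most $\sqrt3\rho+\varepsilon$ in absolute value, and at most $\rho+0.84$ if $\Omega$ is regular. For a uniformly random $d$-regular graph he obtained $2\sqrt{d-1}+1$. We prove the optimal bound $\rho+\varepsilon$ in all these cases, thereby recovering theorems of Friedman and of Bordenave and Collins.

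The proof uses neither long walks nor expansions in $1/n$. A test vector is split into a part of small support and a bounded part. The former is controlled because small sets span few edges. The latter is hidden in Gaussian noise, after which a first-moment estimate gives the sharp constant.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Random $d$-regular graphs}

Fix $d\ge3$. For a $d$-regular graph $\Gamma$ on $n$ vertices, write $\lambda(\Gamma)$ for the norm of its adjacency matrix on the space of functions with sum zero.\footnote{Graphs may have loops and multiple edges unless they are called simple. A loop is counted twice in the degree, in the adjacency matrix, and in any sum over the edges at a vertex.} By the Alon--Boppana bound \cite{Nil91}, $\lambda(\Gamma)\ge2\sqrt{d-1}-o(1)$. Alon \cite{Alo86} conjectured that a random graph attains this bound asymptotically almost surely (a.a.s.), that is, with probability tending to $1$ as $n\to\infty$. Friedman \cite{Fri08} proved the conjecture.

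\begin{thm}[Friedman]\label{thm:regular}
Let $d\ge3$ and $\varepsilon>0$. A uniformly random simple $d$-regular graph $\Gamma$ on the vertex set $[n]$, with $dn$ even, satisfies a.a.s.
\[
\lambda(\Gamma)<2\sqrt{d-1}+\varepsilon .
\]
\end{thm}

Most work on this problem estimates traces, following Broder and Shamir \cite{BS87}. Friedman's proof does so after removing rare dense subgraphs, called tangles. Puder \cite{Pud15} found a shorter route to the bound $2\sqrt{d-1}+1$ through the theory of word maps, and Bordenave \cite{Bor20} gave a shorter proof of the full theorem using non-backtracking walks. Much finer results come from a detailed study of the Green function \cite{HMY}.

The simplest previous proof that we know of is the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. It has four parts. Expected traces of words are shown to be rational in $1/n$. The Markov brothers' inequality turns this into an expansion with a uniform error term. The expansion is extended to smooth test functions, with Schwartz distributions as coefficients. Finally, the support of the first-order coefficient is located by counting words.

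There is an older approach, due to Kahn and Szemer\'edi \cite{FKS89}, which bounds the Rayleigh quotient of every test vector by a union bound. It gives $O(\sqrt d)$ but misses the constant. The point of the present paper is that a direct argument of this kind becomes sharp when Gaussian noise is added to the test vector. None of the four parts above is then needed. Our tools are a Schur complement, a union bound over small sets, Jensen's inequality and two Gaussian integrals in the plane.

\subsection*{Random coverings of a fixed base graph}

Let $\Omega$ be a finite connected graph with at least one edge. A \emph{random $n$-covering} $\Gamma$ of $\Omega$ has vertex set $V(\Omega)\times[n]$. Each edge of $\Omega$, from $u$ to $v$ say, receives an independent uniform permutation $\sigma\in S_n$ and gives rise to the $n$ edges joining $(u,i)$ to $(v,\sigma(i))$. The sets $\{v\}\times[n]$ are the \emph{fibers}.

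The functions that sum to zero on every fiber form an invariant subspace for the adjacency operator. The same holds for the Markov operator, which averages a function over the neighbors of a vertex. The eigenvalues on this subspace are called \emph{new}, and we write $\lambda_A(\Gamma)$ and $\lambda_M(\Gamma)$ for their largest absolute values. Let $\rho_A(\Omega)$ and $\rho_M(\Omega)$ be the spectral radii of the two operators on the universal covering tree of $\Omega$.

Friedman \cite{Fri03} conjectured that a.a.s.\ $\lambda_A(\Gamma)<\rho_A(\Omega)+\varepsilon$. Puder \cite{Pud15} came within a factor of $\sqrt3$ for both operators, and within an additive $0.84$ for regular $\Omega$. The regular case was settled in \cite{FK14,Bor20} and the general case by Bordenave and Collins \cite{BC19}. Other proofs appear in \cite{CGTV} and, recently, in \cite{Par26}. Our argument gives the general case with no additional work.

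\begin{thm}[Bordenave--Collins]\label{thm:cover}
Let $\Gamma$ be a random $n$-covering of $\Omega$ and let $\varepsilon>0$. Then a.a.s.
\[
\lambda_A(\Gamma)<\rho_A(\Omega)+\varepsilon\qquad\text{and}\qquad\lambda_M(\Gamma)<\rho_M(\Omega)+\varepsilon .
\]
\end{thm}

The $d$-regular tree has spectral radius $2\sqrt{d-1}$ \cite{Kes59}, so the following is a special case. For its second sentence, take $\Omega$ to be two vertices joined by $d$ edges.

\begin{cor}\label{cor:regular}
If $\Omega$ is $d$-regular, $d\ge3$, then for every $\varepsilon>0$, a.a.s.\ $\lambda_A(\Gamma)<2\sqrt{d-1}+\varepsilon$. In particular, this bounds the absolute values of the eigenvalues of a union of $d$ independent random perfect matchings between two $n$-sets, apart from one copy each of $\pm d$.
\end{cor}

These statements contain the main results of \cite{Pud15}, namely Theorems 1.1, 1.4 and 1.5 and Corollary 1.6 there. What is new here is the proof. Table \ref{tab:results} places it among earlier ones. The papers \cite{BC19,CGTV,Par26} prove more than we do: they treat arbitrary polynomials in random permutation matrices, and the last two bound the failure probability by a power of $n$.

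\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Source & Graphs & Bound & Method\\
\hline\hline
\cite{FKS89} & regular & $O(\rho)$ & Rayleigh quotients\\
\cite{Fri08} & regular & $\rho+\varepsilon$ & traces, removal of tangles\\
\cite{Pud15} & any base & $\sqrt3\rho+\varepsilon$ & traces, word maps\\
\cite{Pud15} & regular base & $\rho+0.84$ & traces, word maps\\
\cite{FK14,Bor20} & regular base & $\rho+\varepsilon$ & non-backtracking traces\\
\cite{BC19} & any base & $\rho+\varepsilon$ & matrix-valued non-backtracking traces\\
\cite{CGTV} & any base & $\rho+\varepsilon$ & traces, polynomial method\\
\hline
This paper & any base & $\rho+\varepsilon$ & Rayleigh quotients, Gaussian noise\\
\hline
\end{tabular}
\caption{Some upper bounds on the new eigenvalues, with $\rho$ the spectral radius of the covering tree.}
\label{tab:results}
\end{table}

Several of our ingredients have a history. The closest work in method is that of Backhausz and Szegedy \cite{BS19}, extended by Dembo and McKenzie \cite{DM26}. There, entropy inequalities and Gaussian smoothing show that almost eigenvectors of random graphs are Gaussian. In \cite{BS19}, however, the bound $2\sqrt{d-1}$ on the eigenvalue is imported from Friedman's theorem. Our Proposition \ref{prop:first} is a variational form of the edge--vertex entropy inequality \cite{Bow10,BS18}. Austin \cite{Aus25} has developed a related annealed entropy for Haar unitary matrices.

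Identity \eqref{eq:det} is the Floquet formula of Banks, Breuer, Garza-Vargas, Seelig and Simon \cite{BBGSS}, which we reprove by their method of differentiation. The form $Q$ below is a Bethe Hessian \cite{WF09,SKZ14}, and the idea that instability of the Bethe solution conflicts with an annealed bound is familiar from statistical physics; see \cite{CEJKK}. Proposition \ref{prop:small} is akin to Hayes's eigenvalue bound for sparse graphs \cite{Hay06}. Treating the large and small entries of a vector separately goes back to \cite{FKS89}.

Beyond textbook analysis and probability, the proof quotes only two facts: Kesten's value $2\sqrt{d-1}$, and the relation between the configuration model and simple graphs, stated in Section \ref{sec:complete}.

\section{Overview of the Proof}

This informal outline is restricted to $d$-regular graphs. Write a number $z>2\sqrt{d-1}$ as $z=\theta^{-1}+(d-1)\theta$ with $0<\theta<1/\sqrt{d-1}$. We want to show that $z-A$ is almost nonnegative on vectors with sum zero.

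\subsection*{Step I: A quadratic form}

The form $\langle\xi,(z-A)\xi\rangle$ is a positive multiple of
\[
Q(\xi)=\|\xi\|^2+\sum_{uv\in E}q_\theta(\xi_u,\xi_v),
\]
where
\begin{equation}\label{eq:q}
q_\theta(\alpha,\beta)=\frac{\theta^2(\alpha^2+\beta^2)-2\theta\alpha\beta}{1-\theta^2}.
\end{equation}
The function $q_\theta$ has a probabilistic meaning. The density of a pair of standard Gaussians with correlation $\theta$, relative to an independent pair, is
\begin{equation}\label{eq:mehler}
\kappa_\theta=(1-\theta^2)^{-1/2}\exp(-q_\theta/2).
\end{equation}

\subsection*{Step II: Vectors of small support}

We have $q_\theta(\alpha,\beta)\ge-\min(\alpha^2,\beta^2)$, and a small set of vertices spans barely more edges than it has vertices. Hence $Q$ is almost nonnegative on vectors of small support. This step also disposes of tangles.

\subsection*{Step III: A first moment}

For $y\in\R^V$, let $F(y)$ be the logarithm of the product of $\kappa_\theta(y_u,y_v)$ over the edges $uv$, each factor being divided by the average of $\kappa_\theta(y_u,y_v)$ over all pairs $u,v$. The edges of $\Gamma$ behave like independent random pairs, so after rounding $y$, the expectation of $\exp F(y)$ is at most polynomial in $n$. Integrating against the standard Gaussian measure $\gamma$ and applying Jensen's inequality, we get
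\begin{equation}\label{eq:overview}
\Ex_PF-\KL(P\|\gamma)\le o(n)
\end{equation}
simultaneously for all distributions $P$ of $y$. Here $\KL$ denotes relative entropy.

\subsection*{Step IV: Bounded vectors}

Take $P$ to be a centered Gaussian measure whose covariance imitates the resolvent $(z-A_T)^{-1}$ of the tree. A determinant formula shows that for this $P$ the left side of \eqref{eq:overview} is $o(n)$, so there is no room to spare. Now move the mean of $P$ to $s\xi$, where $\xi$ is bounded and has sum zero, and $s$ is small. The left side changes by $-\frac12s^2Q(\xi)+O(s^4n)$. The inequality must still hold, so $Q(\xi)\ge-O(s^2n)$.

\subsection*{Step V: Splitting}

Truncation at a suitable height writes any vector as a bounded vector plus a vector of small support, with a negligible cross term.

\medskip
Section \ref{sec:prelim} sets up the models and carries out Step I. Steps II--V occupy Sections \ref{sec:small}--\ref{sec:complete}, in this order.

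\section{Preliminaries: The Models and the Covering Tree}\label{sec:prelim}

\subsection{The models}

We treat two models of a random weighted graph $\Gamma=(V,E)$ at once. In both, $V$ is divided into \emph{fibers} of size $n$ and $E$ is divided into \emph{classes}.

\begin{itemize}
\item \emph{The covering model.} $\Gamma$ is a random $n$-covering of $\Omega$. A class consists of the $n$ edges above one edge of $\Omega$. The tree $T$ is the universal cover of $\Omega$.
\item \emph{The configuration model.} Each of $n$ vertices carries $d\ge3$ half-edges, and the $dn$ half-edges are paired uniformly at random. There is one fiber and one class, and $T$ is the $d$-regular tree.
\end{itemize}

Each class is given a fixed real weight, and $a_e$ is the weight of the class of $e$. The weighted adjacency matrix is the symmetric matrix $A$ with
\[
\langle x,Ax\rangle=2\sum_{e=uv}a_ex_ux_v .
\]
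Sums over $v$ and over $e=uv$ always run over $V$ and $E$. The tree $T$ covers every component of $\Gamma$. Let $A_T$ be its adjacency operator with the lifted weights, and put $\rho=\|A_T\|$. Call $x\in\R^V$ \emph{balanced} if it sums to zero on every fiber. Everything will follow from the next theorem.

\begin{thm}\label{thm:main}
In either model, for every $\varepsilon>0$, a.a.s.\ all balanced $x$ satisfy $\langle x,Ax\rangle\le(\rho+\varepsilon)\|x\|^2$.
\end{thm}

Fix $z>\rho$. The letter $C$ denotes positive constants that depend only on the model, the weights and $z$. The symbol $o(n)$ denotes a random variable whose ratio to $n$ tends to $0$ in probability, and similarly for $o(1)$ and $o(n^2)$. Such terms may depend on $\Gamma$ and on parameters fixed in advance, but never on a test vector. Note that $n\le|V|,|E|\le Cn$, and that all degrees are at most $C$.

\subsection{The resolvent of the tree}

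For a continuous function $f$, let $f(A_T)_v$ be the diagonal entry of $f(A_T)$ at a lift of $v\in V$. Let $f(A_T)_e$ be the entry indexed by the two ends of a lift of $e\in E$. By the symmetries of $T$, these numbers depend only on the fiber of $v$ and the class of $e$. Put
\[
R=(z-A_T)^{-1},\qquad g_v=R_v,\qquad r_e=R_e,\qquad\theta_e=\frac{r_e}{\sqrt{g_ug_v}}\quad(e=uv).
\]
Since $R$ is positive definite, $g_v>0$ and $|\theta_e|<1$. With $q_\theta$ as in \eqref{eq:q}, define
\[
Q(\xi)=\|\xi\|^2+\sum_{e=uv}q_{\theta_e}(\xi_u,\xi_v),\qquad\xi\in\R^V .
\]

\begin{lem}\label{lem:tree}
If $x_v=\sqrt{g_v}\,\xi_v$ for all $v$, then $\langle x,(z-A)x\rangle=Q(\xi)$. Moreover,
\begin{equation}\label{eq:det}
\sum_v(\log R)_v=\sum_v\log g_v+\sum_e\log(1-\theta_e^2).
\end{equation}
\end{lem}

\begin{proof}
Let $H=z-A_T$. Let $J=\{u,v\}$ be an edge of $T$, and let $W$ be the set of all other vertices. By the Schur complement formula,
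\[
(R_{JJ})^{-1}=H_{JJ}-H_{JW}(H_{WW})^{-1}H_{WJ}.
\]
No path inside $W$ joins a neighbor of $u$ to a neighbor of $v$, so the subtracted matrix is diagonal. Comparing off-diagonal entries gives the first identity below. The second is the diagonal of $HR=I$:
\begin{equation}\label{eq:green}
a_e=\frac{r_e}{g_ug_v-r_e^2},\qquad zg_v=1+\sum_{e\ni v}a_er_e .
\end{equation}
Thus $a_e\sqrt{g_ug_v}=\theta_e/(1-\theta_e^2)$ and $zg_v=1+\sum_{e\ni v}\theta_e^2/(1-\theta_e^2)$. Substituting these in
\[
\langle x,(z-A)x\rangle=\sum_vzg_v\xi_v^2-2\sum_{e=uv}a_e\sqrt{g_ug_v}\,\xi_u\xi_v
\]
gives $Q(\xi)$.

Regard the right side of \eqref{eq:det} as a function $B$ of the variables $g_v$ and $r_e$. By \eqref{eq:green}, $\partial B/\partial g_v=z$ and $\partial B/\partial r_e=-2a_e$. Summing the second identity in \eqref{eq:green} gives $z\sum_vg_v-2\sum_ea_er_e=|V|$. Now let $z$ vary in $(\rho,\infty)$ and differentiate this equation:
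\[
\frac{dB}{dz}=z\sum_vg_v'-2\sum_ea_er_e'=-\sum_vg_v .
\]
The left side of \eqref{eq:det} has the same derivative, since $\frac{d}{dz}\log R=-R$. As $z\to\infty$ we have $zR\to I$ in norm, so the difference of the two sides tends to $0$.
\end{proof}

Completing the square gives $q_\theta(\alpha,\beta)+\alpha^2=(\alpha-\theta\beta)^2/(1-\theta^2)\ge0$. By symmetry,
\begin{equation}\label{eq:min}
q_\theta(\alpha,\beta)\ge-\min(\alpha^2,\beta^2).
\end{equation}

\subsection{Two standard properties of $\Gamma$}

\begin{lem}\label{lem:local}
The following hold in both models.
\begin{enumerate}
\item For every continuous $f:\R\to\R$,
\[
\sum_v|f(A)_{vv}-f(A_T)_v|+\sum_{e=uv}|f(A)_{uv}-f(A_T)_e|=o(n).
\]
\item For every $\eta\in(0,1)$ there is $\delta\in(0,1)$ such that a.a.s.\ every $U\subseteq V$ with $|U|\le\delta n$ spans at most $(1+\eta)|U|$ edges.
\end{enumerate}
\end{lem}

\begin{proof}
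A \emph{possible edge} is a prescribed value $\sigma(i)=j$ of one of the permutations, or a pair of half-edges, according to the model. At most $C$ possible edges join two given vertices, distinct or not. Any $k$ distinct possible edges are all present with probability at most $(3/n)^k$. To see this, note that $\ell(\ell-1)\cdots(\ell-k+1)\ge(\ell!)^{k/\ell}\ge(\ell/3)^k$ for $k\le\ell$. For coverings, apply this to each permutation with $\ell=n$. For pairings, take $\ell=dn/2$ and use $dn-2i-1\ge\ell-i$ for $0\le i<\ell$.

(1) It follows that the expected number of cycles of length $k$ is at most $C^k$. If $f$ is a polynomial, the summands are bounded. They vanish unless the ball of radius $\deg f+1$ around $v$ contains a cycle, because otherwise both entries count the same weighted walks. The sum therefore has bounded expectation. For general $f$, approximate it uniformly by polynomials on a fixed interval containing the spectra of $A$ and $A_T$.

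(2) Let $k=\lfloor(1+\eta)j\rfloor+1$. The probability that some set of $j\ge1$ vertices spans at least $k$ edges is at most
\[
\binom{|V|}{j}\binom{Cj^2}{k}\Big(\frac3n\Big)^k\le\Big(\frac{C_1n}{j}\Big)^j\Big(\frac{C_1j}{n}\Big)^k\le\Big(C_1^3\,(j/n)^\eta\Big)^j
\]
for some constant $C_1\ge1$, provided $C_1j\le n$. Choose $\delta$ with $C_1^3\delta^\eta\le1/2$. For $j\le\delta n$ the bound is at most $2^{-j}$, and for fixed $j$ it tends to $0$. So its sum over $j\le\delta n$ tends to $0$.
\end{proof}

\section{Vectors of Small Support}\label{sec:small}

\begin{prop}\label{prop:small}
For every $\eta\in(0,1)$ there is $\delta\in(0,1)$ such that a.a.s.\ $Q(\xi)\ge-\eta\|\xi\|^2$ for all $\xi$ supported on at most $\delta n$ vertices.
\end{prop}

\begin{proof}
Take $\delta$ from Lemma \ref{lem:local}(2). For $t>0$ let $U_t=\{v:\xi_v^2>t\}$, and let $E(U_t)$ be the set of edges it spans. Then
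\[
\sum_{e=uv}\min(\xi_u^2,\xi_v^2)=\int_0^\infty|E(U_t)|\,dt\le(1+\eta)\int_0^\infty|U_t|\,dt=(1+\eta)\|\xi\|^2 .
\]
The claim follows from \eqref{eq:min}.
\end{proof}

\section{The First Moment}\label{sec:first}

A \emph{step kernel} is a symmetric function $K:\R^2\to(0,\infty)$ that is constant on products of cells of some partition of $\R$ into finitely many intervals. Fix one step kernel for each class, and write $K_e$ for the kernel of the class of $e$. The edges in this class run between two fibers $V_e^-$ and $V_e^+$, which may coincide. For $y\in\R^V$ put
\[
\overline K_e(y)=\frac1{n^2}\sum_{u\in V_e^-}\sum_{v\in V_e^+}K_e(y_u,y_v),\qquad
F(y)=\sum_{e=uv}\log\frac{K_e(y_u,y_v)}{\overline K_e(y)} .
\]
Let $\gamma$ be the standard Gaussian measure on $\R^V$. For a probability measure $P$ with a density, let $\KL(P\|\gamma)=\Ex_P\log(dP/d\gamma)$.

\begin{prop}\label{prop:first}
For every nondegenerate Gaussian measure $P$ on $\R^V$, which may depend on $\Gamma$,
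\[
\Ex_PF-\KL(P\|\gamma)\le o(n),
\]
and the $o(n)$ term does not depend on $P$.
\end{prop}

\begin{proof}
We first compare shuffling with independent sampling. Consider a word of length $\ell$ in which at most $N$ different letters occur, with multiplicities $\ell_i\ge1$. Draw $\ell$ letters from it independently, with replacement. The result is a rearrangement of the word with probability
\[
\ell!\prod_i\frac{(\ell_i/\ell)^{\ell_i}}{\ell_i!}\ge\prod_i\frac1{\ee\sqrt{\ell_i}}\ge(3\sqrt\ell)^{-N},
\]
by the bounds $(j/\ee)^j\le j!\le\ee\sqrt j\,(j/\ee)^j$. Conditioned on this event, it is a uniformly random rearrangement. So replacing independent sampling by a shuffle multiplies the expectation of a nonnegative function by at most $(3\sqrt\ell)^N$.

Fix $y$, and take a partition of $\R$ into $N$ intervals that serves all the kernels. The letter of a vertex $v$ is the interval containing $y_v$. The product $\prod_e\overline K_e(y)$ is not random, since the classes have fixed sizes.

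In the covering model the classes are independent, and each is obtained by shuffling the letters of $V_e^+$ and matching them in order with $V_e^-$. Under independent sampling, the product of the kernel over the class would have expectation
\[
\prod_{u\in V_e^-}\Big(\frac1n\sum_{v\in V_e^+}K_e(y_u,y_v)\Big)\le\overline K_e(y)^n,
\]
by the AM--GM inequality. In the configuration model, give each half-edge the letter of its vertex, shuffle the $dn$ half-edges and pair consecutive ones. Under independent sampling, the product would have expectation exactly $\overline K_e(y)^{dn/2}$.

In both models, therefore, $\Ex_\Gamma\exp F(y)\le(Cn)^{CN}$ for every $y$. By Fubini's theorem and Markov's inequality, a.a.s.\ $\int\exp F\,d\gamma\le n(Cn)^{CN}$. Finally, Jensen's inequality gives, for every $P$,
\[
\Ex_PF-\KL(P\|\gamma)=\Ex_P\log\Big(\exp F\cdot\frac{d\gamma}{dP}\Big)\le\log\int\exp F\,d\gamma .\qedhere
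\]
\end{proof}

\section{Bounded Vectors}\label{sec:bounded}

Let $\mu(\xi)$ be the largest absolute value of the average of $\xi$ over a fiber. This section proves the following.

\begin{prop}\label{prop:bounded}
For every $\eta>0$, a.a.s.\ all $\xi\in[-1,1]^V$ satisfy
\[
Q(\xi)\ge-2|E|\big(\mu(\xi)^2+\eta\big).
\]
\end{prop}

\subsection{Two Gaussian integrals}

For $|\theta|<1$ let $\Lambda_\theta=\left(\begin{smallmatrix}1&\theta\\ \theta&1\end{smallmatrix}\right)$. The function $\kappa_\theta$ of \eqref{eq:mehler} is the density of $\Nor(0,\Lambda_\theta)$ relative to $\Nor(0,I)$. For $m=(m_1,m_2)\in\R^2$ we have
\begin{align}
\Ex_{\Nor(m,\Lambda_\theta)}\log\kappa_\theta&=-\tfrac12\log(1-\theta^2)-\tfrac12q_\theta(m),\label{eq:int1}\\
\Ex_{\Nor(m,I)}\,\kappa_\theta&=\exp(\theta m_1m_2).\label{eq:int2}
\end{align}
The first holds because the quadratic form $q_\theta$ has mean zero under $\Nor(0,\Lambda_\theta)$. The left side of the second equals $\Ex\exp(\langle m,Y\rangle-\|m\|^2/2)$ with $Y\sim\Nor(0,\Lambda_\theta)$, which is $\exp(\frac12\langle m,(\Lambda_\theta-I)m\rangle)$.

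We need these formulas, up to a small error, for a step kernel.

\begin{lem}\label{lem:round}
Given $|\theta|<1$ and $\delta>0$, there are a step kernel $K$ and $\tau>0$ with the following property. Let $Y$ be a Gaussian pair with mean $m\in[-1,1]^2$ and covariance $\Lambda$.
\begin{enumerate}
\item If $\Lambda$ is entrywise within $\tau$ of $\Lambda_\theta$, then $\Ex\log K(Y)\ge-\frac12\log(1-\theta^2)-\frac12q_\theta(m)-\delta$.
\item If $\Lambda$ is entrywise within $\tau$ of $I$, then $\Ex K(Y)\le\exp(\theta m_1m_2)+\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K_N$ be $\kappa_\theta$ with both arguments rounded toward zero to the grid $\{j/N:|j|\le N^2\}$. Then $K_N\to\kappa_\theta$ pointwise. For a constant $c=c(\theta)$ we have $|\log K_N(y)|\le c(1+\|y\|^2)$ and, by \eqref{eq:min}, $K_N(y)\le c\exp(\|y\|^2/4)$. After enlarging $c$, the densities of $\Nor(m,\Lambda_\theta)$ and $\Nor(m,I)$ are at most $c\exp(-\|y\|^2/5)$ and $c\exp(-\|y\|^2/3)$ respectively, for all $m\in[-1,1]^2$. By dominated convergence, some $K=K_N$ satisfies \eqref{eq:int1} and \eqref{eq:int2} up to an error of $\delta/2$, for all such $m$.

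Both $K$ and $\log K$ are bounded. The total variation distance between $\Nor(m,\Lambda)$ and $\Nor(m,\Lambda')$ does not depend on $m$, and tends to $0$ as $\Lambda$ approaches an invertible $\Lambda'$. So a small enough $\tau$ adds at most $\delta/2$ to the error.
\end{proof}

\subsection{The noise}

The function $\varphi(t)=1/(z-\min(t,\rho))$ is continuous, positive and bounded on $\R$, and $\varphi(A_T)=R$. Whatever the spectrum of $A$ may be, the matrix
\[
S_{uv}=\frac{\varphi(A)_{uv}}{\sqrt{g_ug_v}}\qquad(u,v\in V)
\]
is positive definite with $\|S\|\le C$. Lemma \ref{lem:local}(1) for $f=\varphi$, and the bound on the norm, give
\begin{equation}\label{eq:S}
\sum_v|S_{vv}-1|+\sum_{e=uv}|S_{uv}-\theta_e|=o(n),\qquad\sum_{u,v\in V}S_{uv}^2\le Cn .
\end{equation}
The same lemma for $f=\log\varphi$, together with \eqref{eq:det}, gives
\begin{equation}\label{eq:logdet}
\log\det S=\tr\log\varphi(A)-\sum_v\log g_v=\sum_e\log(1-\theta_e^2)+o(n).
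\end{equation}

\subsection{Proof of Proposition \ref{prop:bounded}}

Fix $s\in(0,1)$ with $3s^2<\eta$. For each class take the kernel $K_e$ of Lemma \ref{lem:round}, with $\theta=\theta_e$ and $\delta=s^4$. Let $\tau$ be the smallest of the corresponding tolerances. These choices do not involve $n$, $\Gamma$ or $\xi$. We apply Proposition \ref{prop:first} to
\[
P=\Nor(s\xi,S),
\]
which requires three quantities.

\emph{The entropy.} By the formula for the relative entropy of Gaussian measures, \eqref{eq:S} and \eqref{eq:logdet},
\begin{align}
\KL(P\|\gamma)&=\tfrac12\big(s^2\|\xi\|^2+\tr S-|V|-\log\det S\big)\notag\\
&=\tfrac12s^2\|\xi\|^2-\tfrac12\sum_e\log(1-\theta_e^2)+o(n).\label{eq:A}
\end{align}

\emph{The edges.} By \eqref{eq:S}, the covariance of $(y_u,y_v)$ under $P$ is within $\tau$ of $\Lambda_{\theta_e}$ for all but $o(n)$ edges $e=uv$. The exceptional edges do not depend on $\xi$, and each contributes a bounded amount. So Lemma \ref{lem:round}(1) gives
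\begin{equation}\label{eq:B}
\Ex_P\sum_{e=uv}\log K_e(y_u,y_v)\ge-\tfrac12\sum_e\log(1-\theta_e^2)-\tfrac12s^2\sum_{e=uv}q_{\theta_e}(\xi_u,\xi_v)-s^4|E|-o(n).
\end{equation}

\emph{The averages.} Again by \eqref{eq:S}, the covariance of $(y_u,y_v)$ is within $\tau$ of $I$ for all but $o(n^2)$ pairs $u,v\in V$. Lemma \ref{lem:round}(2) and the inequality $\exp t\le1+t+t^2$ for $|t|\le1$ give
\begin{align*}
\Ex_P\overline K_e&\le\frac1{n^2}\sum_{u\in V_e^-}\sum_{v\in V_e^+}\exp(\theta_es^2\xi_u\xi_v)+s^4+o(1)\\
&\le1+s^2\mu(\xi)^2+2s^4+o(1).
\end{align*}
Since $\log t\le t-1$, and there are only finitely many classes,
\begin{equation}\label{eq:C}
\Ex_P\sum_e\log\overline K_e\le|E|\big(s^2\mu(\xi)^2+2s^4\big)+o(n).
\end{equation}

Subtract \eqref{eq:A} and \eqref{eq:C} from \eqref{eq:B}. The terms $\log(1-\theta_e^2)$ cancel, leaving
\[
\Ex_PF-\KL(P\|\gamma)\ge-\tfrac12s^2Q(\xi)-|E|\big(s^2\mu(\xi)^2+3s^4\big)-o(n).
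\]
By Proposition \ref{prop:first}, the left side is at most $o(n)$. Dividing by $s^2/2$,
\[
Q(\xi)\ge-2|E|\big(\mu(\xi)^2+3s^2\big)-o(n).
\]
The error term does not depend on $\xi$, and $3s^2<\eta$, so the proposition follows.\qed

\section{Completing the Proof}\label{sec:complete}

\subsection{Proof of Theorem \ref{thm:main}}

Take $z=\rho+\varepsilon/2$ and fix an integer $L\ge2$. Let $\delta$ be given by Proposition \ref{prop:small} with $\eta=1/L$, and consider the set of heights
\[
\mathcal H=\{2^j\delta^{-1/2}:0\le j<L\}.
\]
Apply Proposition \ref{prop:bounded} with $\eta=1/(L\max\mathcal H^2)$, where $\max\mathcal H^2$ is the square of the largest height. A.a.s.\ the conclusions of both propositions hold, and we assume that they do.

Let $\xi$ be balanced with $\|\xi\|^2=n$. For $t\ge0$, the heights below $t$ sum to at most $2t$. Hence
\[
\sum_{h\in\mathcal H}\sum_vh\,(|\xi_v|-h)_+\le2\sum_v\xi_v^2=2n,
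\]
and for some $h\in\mathcal H$ the inner sum is at most $2n/L$. Let $\xi'$ be $\xi$ with its entries clipped to $[-h,h]$, and let $\xi''=\xi-\xi'$. Then $h\|\xi''\|_1\le2n/L$. We bound the three parts of $Q(\xi'+\xi'')$.

\begin{itemize}
\item The support of $\xi''$ has size at most $n/h^2\le\delta n$, and $\|\xi''\|^2\le n$. So $Q(\xi'')\ge-n/L$.
\item Since $\xi$ is balanced and $h\ge1$, we have $\mu(\xi')=\mu(\xi'')\le\|\xi''\|_1/n\le2/L$. Proposition \ref{prop:bounded}, applied to $\xi'/h$, gives $Q(\xi')\ge-2|E|(4/L^2+1/L)$.
\item The matrix of $Q$ has absolute row sums at most $C$. So the cross term is at most $C\|\xi'\|_\infty\|\xi''\|_1\le2Cn/L$ in absolute value.
\end{itemize}

By homogeneity, $Q(\xi)\ge-(C/L)\|\xi\|^2$ for all balanced $\xi$, with $C$ independent of $L$. Since $g$ is constant on fibers, $x$ is balanced exactly when $\xi=x/\sqrt g$ is. Lemma \ref{lem:tree} now gives
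\[
\langle x,Ax\rangle\le\Big(z+\frac{C}{L\min_vg_v}\Big)\|x\|^2
\]
for all balanced $x$. For large $L$ the coefficient is at most $\rho+\varepsilon$.\qed

\subsection{Proof of Theorems \ref{thm:regular} and \ref{thm:cover}}

Changing the sign of all weights replaces $A$ by $-A$ and preserves $\rho$. So Theorem \ref{thm:main} shows that for every $\varepsilon>0$, a.a.s.\ every eigenvalue of $A$ with a balanced eigenvector is less than $\rho+\varepsilon$ in absolute value.

In the covering model with all weights $1$, this is the first assertion of Theorem \ref{thm:cover}. For the second, give an edge $uv$ the weight $(\deg u\cdot\deg v)^{-1/2}$. On both $\Gamma$ and $T$, the weighted adjacency operator is conjugate to the Markov operator through multiplication by $\sqrt{\deg}$. Hence $\rho=\rho_M(\Omega)$. Degrees are constant on fibers, so the conjugation preserves balanced vectors, and the second assertion follows.

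In the configuration model with weight $1$, we have $\rho=2\sqrt{d-1}$ \cite{Kes59}, so a.a.s.\ $\lambda(\Gamma)<2\sqrt{d-1}+\varepsilon$. By \cite{Bol80}, the probability that $\Gamma$ is simple tends to $\exp((1-d^2)/4)>0$, and conditioned on being simple, $\Gamma$ is uniform among the simple $d$-regular graphs on $[n]$. An a.a.s.\ event remains one after this conditioning. This proves Theorem \ref{thm:regular}, for odd and even $d$ alike.\qed

\section{Open Questions}

\begin{itemize}
\item We have kept $\varepsilon$ fixed. How fast may it tend to $0$ with $n$ in this argument?
\item Does the proof extend to matrix-valued weights? This would give the full strong convergence theorem of \cite{BC19}.
\item The model enters only through Lemma \ref{lem:local} and Proposition \ref{prop:first}. Do they have useful analogues for random coverings of surfaces or of higher-dimensional complexes, where the permutations must satisfy relations?
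\end{itemize}

\end{document}
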